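\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}^{2\times2}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hu}{\mathcal{H}^1}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\partial}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\res}{\mathbin{\llcorner}}
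\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \textit{#2}\ }
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Per}{Per}

\title[Linearised polycrystals and the Read--Shockley law]{Linearised polycrystals without separation and the sharp Read--Shockley constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the $\Gamma$-limit of the energy of a planar system of about $N_\e$ edge dislocations, with lattice spacing $\e$, in the whole range $|\log\e|\ll N_\e\ll1/\e$. No separation between dislocations is assumed, and the elastic energy may be linear or geometrically nonlinear. The correct scaling is $N_\e|\log(\e N_\e)|$. The limit is the energy of linearised polycrystals, which Fanzon, Palombaro and Ponsiglione obtained for linear elasticity, well separated dislocations and subpolynomial $N_\e$.

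As a consequence we find the sharp constant in the Read--Shockley law for the Lauteri--Luckhaus energy with Burgers vectors in a lattice. The main tool is a rigidity estimate in domains with many holes, whose constant does not depend on their sizes or positions.

\vskip.3truecm\noindent Keywords: Dislocations, Grain boundaries, Geometric rigidity, $\Gamma$-convergence.
\vskip.1truecm\noindent Mathematics Subject Classification: 49J45, 74B20, 74N15.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two grains of a crystal whose orientations differ by a small angle $\theta$ can be joined along a wall of edge dislocations. If $\e$ is the lattice spacing, the dislocations lie at distance of order $\e/\theta$, and each of them strains the crystal only up to that distance. Read and Shockley \cite{RS} computed the energy per unit length of such a wall and found
\begin{equation}\label{RS}
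E_0\,\theta\,(A+|\log\theta|)\,.
\end{equation}
Their computation prescribes the positions of the dislocations. A variational theory should derive both the grains and the constant $E_0$ from energy minimisation.

Fanzon, Palombaro and Ponsiglione \cite{FPP} did this for infinitesimal angles. They work in the linear core radius model of Garroni, Leoni and Ponsiglione \cite{GLP}, with $N_\e\gg|\log\e|$ dislocations. They prove that the energy, divided by $N_\e|\log\e|$, $\Gamma$-converges to
\begin{equation}\label{intro limit}
\int_\Om Q(S)\,dx+\int_\Om\f(Du)\,.
\end{equation}
Here $Q$ is the quadratic elastic energy density, $S$ is a symmetric strain, $u$ is the infinitesimal rotation angle of the lattice, and $\f$ is the relaxed self-energy of a dislocation. Under piecewise constant boundary data this functional has piecewise constant minimisers, which they call \emph{linearised polycrystals}. Their theorem requires the dislocations to be at mutual distance at least $\rho_\e$, where $\rho_\e\gg\e^s$ for all $s>0$ and $N_\e\rho_\e^2\to0$. Thus $N_\e$ must grow more slowly than every power of $1/\e$.

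More is known at the two ends of the range $|\log\e|\ll N_\e\ll1/\e$. For linear elasticity, separation was removed by De Luca, Garroni and Ponsiglione \cite{DGP} when $N_\e$ is bounded, and by Ginster \cite{Gin} when $N_\e\approx|\log\e|$. In the latter regime M\"uller, Scardia and Zeppieri \cite{MSZ} treated nonlinear energies, with separation. For $N_\e\approx1/\e$, Lauteri and Luckhaus \cite{LL} introduced a nonlinear model with no constraint on the positions of the defects, and proved upper and lower bounds of order $\theta|\log\theta|$. Fortuna, Garroni and Spadaro \cite{FGS} showed that this model, with Burgers vectors in a lattice, $\Gamma$-converges to an interfacial energy. Its density $\Phi$ lies between two different multiples of $\theta|\log\theta|$. Scardia and Tolotti \cite{ST} gave an explicit upper bound for every Bravais lattice. Grabner and Theil \cite{GT} proved \eqref{RS}, with the sharp $E_0$ and an error $O(\theta)$, for periodic configurations of equal dislocations in isotropic linear elasticity. They record as open whether the two constants in the Lauteri--Luckhaus bounds can be made to agree.

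In this paper we treat the whole intermediate range. Theorem \ref{thm:gamma} states that, whenever $|\log\e|\ll N_\e\ll1/\e$, the energy divided by
\[
N_\e\,|\log(\e N_\e)|
\]
$\Gamma$-converges to \eqref{intro limit}. The dislocation cores may be placed anywhere and may overlap, and the elastic energy may be linear or nonlinear. The scaling agrees with that of \cite{FPP} for subpolynomial $N_\e$, and is smaller by the factor $1-\alpha$ for $N_\e=\e^{-\alpha}$. Neither end of the range can be included: for $N_\e\approx|\log\e|$ the two terms of the limit are coupled \cite{GLP}, and for $N_\e\approx1/\e$ the orientation can change only by jumps \cite{FGS}.

Since $\e N_\e$ may vanish arbitrarily slowly, the theorem also determines the small angle behaviour of $\Phi$. For the square lattice $\tau\Z^2$ and the energy density $\dist^2(\cdot,SO(2))$ we obtain
\begin{equation}\label{intro RS}
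\lim_{\theta\to0}\frac{\Phi(Re^{\theta J},R,\nu)}{|\theta|\,|\log|\theta||}=\frac{\tau}{4\pi}\big(|R\nu\cdot e_1|+|R\nu\cdot e_2|\big)\,,
\end{equation}
where $R\in SO(2)$, $\nu$ is the normal to the interface and $J$ is the rotation by $\pi/2$. This is the Read--Shockley constant, with its dependence on the inclination of the boundary. For lattice valued Burgers vectors, it answers the question in \cite{GT}, as well as the question in \cite[Section 7]{FPP} of recovering \eqref{intro limit} from the model of \cite{LL} at small angles.

The difficulty lies in the lower bound. We use the ball construction of Jerrard \cite{Jer} and Sandier \cite{San}, which was adapted to edge dislocations in \cite{DGP,Gin}. A ball that grows for a long time without merging sweeps a thick annulus, where the sharp self-energy can be collected. Thin annuli give no such bound, because their Korn constants degenerate. The number of mergers is at most the number of balls, but a single merger may involve a large Burgers vector. Proposition \ref{prop:split} controls this loss. It shows that a field with elastic energy $\D$, curl-free outside $n$ discs, splits into a part with total variation at most $C\sqrt{n\D}$ and a part with $L^2$ norm at most $C\sqrt\D$. The loss due to thin annuli is then of relative order $|\log(\e N_\e)|^{-1/2}$. This proposition takes the place of the foliation argument of \cite{LL}. Its proof uses a thick--thin decomposition of the perforated domain, in the spirit of the partitions into dyadic rings of \cite{CDPX}.

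Section \ref{sec:setting} describes the model, and Section \ref{sec:prel} collects known tools. The rigidity estimate is proved in Section \ref{sec:split} and the $\Gamma$-convergence result in Section \ref{sec:gamma}. Section \ref{sec:RS} contains the application to the Read--Shockley law.

\section{Setting of the problem}\label{sec:setting}

Let $\Om\subset\R^2$ be a bounded connected open set with Lipschitz boundary, and let $\Sb\subset\R^2$ be a lattice of rank two. Let $J$ be the counter-clockwise rotation by $\pi/2$. For a matrix field $\beta$ we set $\Curl\beta:=\de_1(\beta e_2)-\de_2(\beta e_1)$, so that $\Curl(uJ)=-Du$ for scalar $u$. If $\beta$ is square integrable and curl-free near the boundary of a disc $D$, its circulation
\[
b(D):=\int_{\de D}\beta t\,d\Hu
\]
is defined in the sense of traces; $t$ is the counter-clockwise unit tangent. We write $r(D)$ for the radius of $D$, and $\lambda D$ for the concentric disc of radius $\lambda r(D)$.

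We treat two models at once. Each has a well $\K=\{K(s):s\in\R\}$, an energy density $W$ and an elastic strain $e(F)$.
\begin{itemize}
\item[(L)] \emph{Linear model.} $K(s):=I+sJ$, $e(F):=F^{\rm sym}-I$ and $W(F):=\frac12\C(F-I):(F-I)$. The tensor $\C$ has the usual symmetries and is positive definite on symmetric matrices.
\item[(N)] \emph{Nonlinear model.} $K(s):=e^{sJ}$, so that $\K=SO(2)$, and $e(F):=\sqrt{F^TF}-I$. The function $W$ is continuous, is of class $C^2$ near $SO(2)$, and satisfies \eqref{growth} below. No invariance of $W$ is needed.
\end{itemize}
In both cases $|e(F)|\le\dist(F,\K)$ and
\begin{equation}\label{growth}
C^{-1}\dist^2(F,\K)\le W(F)\le C\dist^2(F,\K)\qquad\text{for all }F\in\M\,.
\end{equation}
We use the notation $\D(\beta;U):=\int_U\dist^2(\beta,\K)\,dx$.

For a closed set $X\subset\R^2$ of defects, let $\Om_\e(X):=\{x\in\Om:\dist(x,X)>\e\}$. We call $\Om\setminus\Om_\e(X)$ the \emph{core region}. A pair $(X,\beta)$ with $\beta\in L^2(\Om;\M)$ is \emph{admissible} if $\beta=I$ in the core region, $\Curl\beta=0$ in $\Om_\e(X)$, and
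\[
b(D)\in\e\Sb\qquad\text{for every closed disc $D\subset\Om$ with }\de D\subset\Om_\e(X)\,.
\]
The value of $\beta$ in the core region is only a convention. Given $\kappa>0$, the energy of an admissible pair is
\[
E_\e(X,\beta):=\frac1{\e^2}\Big(\int_\Om W(\beta)\,dx+\kappa\,|\Om\setminus\Om_\e(X)|\Big)\,.
\]
The second term is the core energy of \cite{LL,FGS}. Some such term is needed once separation is dropped, since otherwise the cores could cover $\Om$ at no cost.

The parameter $\e$ runs along any sequence tending to zero. We assume only that
\begin{equation}\label{regime}
|\log\e|\ll N_\e\ll\frac1\e\,,
\end{equation}
and we set
\[
\theta_\e:=\e N_\e\,,\qquad L_\e:=|\log\theta_\e|\,,\qquad\F_\e:=\frac{E_\e}{N_\e L_\e}\,.
\]
Thus $\theta_\e\to0$, $L_\e\to\infty$ and $L_\e\ll N_\e$. The number $N_\e$ fixes the energy scale and does not constrain $X$.

\section{Preliminaries}\label{sec:prel}

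\subsection{The self-energy}

Let $R\in SO(2)$; in model (L) we always take $R=I$. The quadratic form
\[
Q_R(F):=\tfrac12D^2W(R)[RF,RF]=:\tfrac12\C_RF:F
\]
depends only on $F^{\rm sym}$ and is positive definite on symmetric matrices, by \eqref{growth}. We recall the following facts from \cite[Section 4 and Corollary 6]{GLP}; see also \cite[Proposition 3.2]{FPP}. For $\xi\in\R^2$ there is a $(-1)$-homogeneous field $\beta_0(\xi)$, smooth away from the origin and linear in $\xi$, such that $\Curl\beta_0(\xi)=\xi\delta_0$ and $\Div\C_R\beta_0(\xi)=0$. The self-energy
\[
\psi_R(\xi):=\int_{\de B_1}Q_R(\beta_0(\xi))\,d\Hu
\]
is a positive definite quadratic form. Moreover, if $\gamma$ is curl-free in $\{1<|x|<e^T\}$ and has circulation $\xi$, then
\begin{equation}\label{cell}
\int_{\{1<|x|<e^T\}}Q_R(\gamma)\,dx\ge(T-C)\,\psi_R(\xi)\,.
\end{equation}

The relaxed self-energy is
\begin{equation}\label{phi}
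\f_R(\xi):=\inf\Big\{\sum_k\lambda_k\psi_R(\xi_k):\ \sum_k\lambda_k\xi_k=\xi,\ \lambda_k\ge0,\ \xi_k\in R^T\Sb\Big\}\,,
\end{equation}
where the sums are finite. It is a norm, and $\f_R\le\psi_R$ on $R^T\Sb$. Decomposing $\xi$ along a basis of the lattice costs at most $C_1|\xi|$. Hence only the finitely many $\xi_k\neq0$ with $\psi_R(\xi_k)\le C_1|\xi_k|$ are needed in \eqref{phi}, and the infimum is attained with $\sum_k\lambda_k\le C|\xi|$. For a vector measure $\mu$ we write $\int\f_R(\mu):=\int\f_R(d\mu/d|\mu|)\,d|\mu|$.

When $R=I$ we omit the subscript. Taylor's formula and \eqref{growth} give a bounded nondecreasing function $\omega$, with $\omega(0+)=0$, such that
\begin{equation}\label{taylor}
|W(K+F)-Q(F)|\le\omega(|K-I|+|F|)\,|F|^2\qquad\text{for }K\in\K,\ F\in\M\,.
\end{equation}
Using the polar decomposition in model (N), we deduce
\begin{equation}\label{taylor2}
W(F)=(1+o(1))\,Q(e(F))\qquad\text{as }F\to I\,.
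\end{equation}

\subsection{Korn and rigidity inequalities}

Let $U$ be a disc or an annulus, and let $\beta\in L^2(U;\M)$ be curl-free. Then there is $K\in\K$ such that
\begin{equation}\label{rig}
\int_U|\beta-K|^2\,dx\le C\,\D(\beta;U)\,.
\end{equation}
The constant is universal for discs, and depends only on the ratio of the radii for annuli. This is Korn's inequality in model (L) and \cite[Theorem 3.1]{FJM} in model (N); an annulus is treated as a union of two overlapping sectors. Integrating $(\beta-K)t$ over concentric circles, we see that the circulation $b$ of $\beta$ in an annulus $U$ satisfies
\begin{equation}\label{charge}
|b|^2\le C\int_U|\beta-K|^2\,dx\le C\,\D(\beta;U)\,.
\end{equation}

We also need the version for incompatible fields, which is \cite[Theorem 11]{GLP} in model (L) and \cite[Theorem 3.3]{MSZ} in model (N). If $q$ is an open square, $\beta\in L^2(q;\M)$ and $\Curl\beta$ is a finite measure, then for some $K\in\K$ and a universal constant $C$,
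\begin{equation}\label{rigcurl}
\|\beta-K\|_{L^2(q)}\le C\big(\D(\beta;q)^{1/2}+|\Curl\beta|(q)\big)\,.
\end{equation}

\subsection{The ball construction}

We recall the construction of \cite{Jer,San}. Start from $n$ closed discs with total radius $\rho$. Whenever two discs intersect, \emph{merge} them: replace them by a disc that contains both and whose radius is the sum of their radii. While the discs are disjoint, dilate each about its centre according to $\dot r=r$. This gives families $\B(s)$, $s\ge0$, of at most $n$ disjoint closed discs with total radius $e^s\rho$. Each disc of $\B(s)$ lies in a disc of $\B(s')$ for $s'>s$. The annuli swept by the circles do not overlap, so for $f\ge0$,
\begin{equation}\label{sweep}
\int_0^\infty\sum_{B\in\B(s)}r(B)\int_{\de B}f\,d\Hu\,ds\le\int_{\R^2}f\,dx\,.
\end{equation}

Given $T>0$, we call $B\in\B(s)$ \emph{$T$-free} if it grows without merging during $(s,s+T]$. In this case the open annulus $A_T(B):=\operatorname{int}(e^TB)\setminus B$ meets no disc of $\B(s)$. There are fewer than $n$ mergers, so
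\begin{equation}\label{nonfree}
\int_0^\infty\#\{B\in\B(s):B\text{ is not $T$-free}\}\,ds\le2nT\,.
\end{equation}
A point of $A_T(B)$ is first covered at a time in $(s,s+T]$, and for fixed $s$ these annuli are disjoint. Hence, for $f\ge0$ and $s_1>0$,
\begin{equation}\label{free}
\int_0^{s_1}\sum_{B\in\B(s)\ T\text{-free}}\int_{A_T(B)}f\,dx\,ds\le T\int_{\bigcup\B(s_1+T)}f\,dx\,.
\end{equation}

\section{A rigidity estimate in perforated domains}\label{sec:split}

\begin{proposition}\label{prop:split}
Let $U\subset\R^2$ be bounded and open. Let $B_1,\dots,B_n$ be closed discs, not necessarily disjoint, with centres $x_i$ and radii $r_i>0$. Set
\begin{gather*}
O:=U\setminus\bigcup_iB_i\,,\qquad h(x):=\min_i|x-x_i|\,,\\
V:=\Big\{x\in U\setminus\bigcup_i2B_i:\ 2h(x)<\dist(x,U^c)\Big\}\,.
\end{gather*}
For every curl-free $\beta\in L^2(O;\M)$ there is $G\in C^\infty(O;\M)$ such that
\[
\int_V|\beta-G|^2\,dx\le C\,\D(\beta;O)\,,\qquad\int_V|\nabla G|\,dx\le C\sqrt{n\,\D(\beta;O)}\,,
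\]
where $C$ is a universal constant.
\end{proposition}

\begin{proof}
Write $\D:=\D(\beta;O)$ and $d(x):=\dist(x,O^c)$.

\step{1}{Regularisation.}
Take a Whitney covering of $O$ by discs $D_j\subset O$ with bounded overlap, and a subordinate partition of unity $\chi_j$ with $|\nabla\chi_j|\le C/d$. Let $K_j$ be given by \eqref{rig} on $D_j$, and set $f:=\sum_j\chi_jK_j$. Then $f-\beta=\sum_j\chi_j(K_j-\beta)$ and $\nabla f=\sum_j(K_j-\beta)\otimes\nabla\chi_j$. Hence
\begin{equation}\label{whitney}
\int_O|\beta-f|^2+d^2|\nabla f|^2\,dx\le C\D\,.
\end{equation}
The integral of $d^{-2}$ over $V$ is not bounded in terms of $n$, because of long annuli around isolated clusters of discs. We shall replace $f$ by a constant on these annuli.

\step{2}{Necks.}
For each $i$, consider the connected components $(a,a')$ of the set of $r>0$ with $\de B_r(x_i)\subset O$. Keep those for which $a'>64a$ and no centre $x_j$ with $j<i$ satisfies $|x_j-x_i|\le a$. There are finitely many. Writing $\rho:=|x-x_i|$, we associate with each of them the \emph{neck} $A$ and its inner part $A^\circ$:
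\[
A:=\{4a<\rho<a'/4\}\,,\qquad A^\circ:=\{8a<\rho<a'/8\}\,.
\]
Let $x\in A$. A point of $O^c$ either lies in $\overline B_a(x_i)$, and is then at distance more than $3\rho/4$ from $x$, or it is at distance more than $3\rho$ from $x$. In particular $3\rho/4\le d\le\rho$ in $A$.

The necks are pairwise disjoint. Indeed, suppose that $x\in A$ also lies in a neck centred at $x_j$. Then $|x-x_j|\le\frac43d(x)<3\rho$. Hence $x_j\in\overline B_a(x_i)$ and $j\ge i$. By symmetry $i=j$, and the two necks coincide.

Let $c_A$ be the mean of $f$ on the collar $\{a'/8<\rho<a'/4\}$. If $w$ vanishes on the outer boundary of $A$, integration by parts along rays gives $\|w\|_{L^2(A)}\le\|\rho\,\de_\rho w\|_{L^2(A)}$. Apply this to $f-c_A$ multiplied by a cut-off that goes from $1$ to $0$ across the collar, and use Poincar\'e's inequality on the collar. We obtain
\[
\int_A|f-c_A|^2\,dx\le C\int_Ad^2|\nabla f|^2\,dx\,,
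\]
with $C$ independent of $a'/a$. Choose $\chi_A\in C_c^\infty(A;[0,1])$ with $\chi_A=1$ on $A^\circ$ and $|\nabla\chi_A|\le C/\rho$, and put $G:=f+\sum_A\chi_A(c_A-f)$. By \eqref{whitney},
\begin{equation}\label{G}
\int_O|\beta-G|^2+d^2|\nabla G|^2\,dx\le C\D\,,\qquad\nabla G=0\ \text{ in }\bigcup A^\circ\,.
\end{equation}
On $V$ we have $d\ge h/2$. By the Cauchy--Schwarz inequality it remains to show that
\begin{equation}\label{thick}
\int_{V\setminus\bigcup A^\circ}h^{-2}\,dx\le Cn\,.
\end{equation}

\step{3}{Points outside the necks.}
For each $i$ mark three points: the centre $x_i$, one point of $\de B_i$, and one point of $U^c$ nearest to $x_i$. Let $Y$ be the set of marked points. We claim that every $x\in V\setminus\bigcup A^\circ$ satisfies, with $h=h(x)$,
\begin{equation}\label{spread}
\diam\big(Y\cap B_{100h}(x)\big)\ge h/100\,.
\end{equation}
Suppose not. Let $x_m$ be a centre nearest to $x$, and let $i$ be the least index with $x_i\in B_{100h}(x)$. Then $h\le|x-x_i|<1.01h$.

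Let $B_j$ meet $B_{30h}(x)$. Since $x\notin2B_j$, we have $|x-x_j|<60h$ and $r_j<30h$. So $x_j$ and the marked point of $\de B_j$ lie in $B_{100h}(x)$, which forces $B_j\subset B_{h/50}(x_i)$. Next, suppose that $U^c$ meets $B_{30h}(x)$. Then the marked point $z\in U^c$ nearest to $x_m$ lies in $B_{32h}(x)$. But $|z-x_m|\ge\dist(x,U^c)-h>h$, contrary to our assumption.

Therefore $\{y:h/50\le|y-x_i|\le28h\}\subset O$. By the choice of $i$, the component $(a,a')$ containing $[h/50,28h]$ defines a neck $A$, and $x\in A^\circ$. This contradiction proves \eqref{spread}.

\step{4}{Counting.}
Enumerate $Y$ as $y_1,y_2,\dots$, choosing each $y_k$ so as to maximise its distance $s_k$ from $\{y_1,\dots,y_{k-1}\}$, and set $s_1:=\infty$. The sequence $s_k$ is nonincreasing. Let $x$ satisfy \eqref{spread}, and let $k$ be the last index with $s_k\ge h/300$. Every point of $Y$ is at distance less than $h/300$ from $\{y_1,\dots,y_k\}$. By \eqref{spread} there are thus $j<l\le k$ with $y_j,y_l\in B_{101h}(x)$. It follows that $h/300\le s_l\le202h$. So, for some $l\ge2$,
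\[
|x-y_l|\le Cs_l\qquad\text{and}\qquad h(x)\ge s_l/C\,.
\]
For each $l$, the integral of $h^{-2}$ over the set of such $x$ is at most a universal constant. Since $\#Y\le3n$, this proves \eqref{thick}.
\end{proof}

\section{$\Gamma$-convergence analysis}\label{sec:gamma}

For $R\in SO(2)$, with $R=I$ in model (L), for $S\in L^2(\Om;\M_{\rm sym})$ and $u\in BV(\Om)$, define
\[
\F(R,S,u):=\int_\Om Q_R(S)\,dx+\int_\Om\f_R(Du)\,.
\]

\begin{definition}\label{def:conv}
Admissible pairs $(X_\e,\beta_\e)$ \emph{converge} to $(R,S,u)$ if there are $K_\e\in\K$, with $K_\e\to R$ in model (N), such that
\[
\frac{\beta_\e-K_\e}{\theta_\e}\to u\,RJ\ \text{ in measure in }\Om\,,\qquad\frac{e(\beta_\e)}{\e\sqrt{N_\e L_\e}}\weak S\ \text{ in }L^2(\Om;\M)\,.
\]
\end{definition}

Convergence in measure is natural here. Overlapping cores can cut off small pieces of $\Om$, on which $\beta_\e$ may be any element of $\K$.

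\begin{theorem}\label{thm:gamma}
Assume \eqref{regime}. In both models \textup{(L)} and \textup{(N)} the following hold.
\begin{itemize}
\item[(i)] \textup{(Compactness)} If $\sup_\e\F_\e(X_\e,\beta_\e)<\infty$, then a subsequence converges to some $(R,S,u)$ with $u\in BV(\Om)$.
\item[(ii)] \textup{($\Gamma$-liminf inequality)} If $(X_\e,\beta_\e)$ converges to $(R,S,u)$, then
\[
\F(R,S,u)\le\liminf_{\e\to0}\F_\e(X_\e,\beta_\e)\,.
\]
\item[(iii)] \textup{($\Gamma$-limsup inequality)} For every $(R,S,u)$ there are admissible pairs $(X_\e,\beta_\e)$ converging to it, with $X_\e$ finite, such that
\[
\limsup_{\e\to0}\F_\e(X_\e,\beta_\e)\le\F(R,S,u)\,.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The strain of \cite{FPP} is $(\beta-I)/\e$ in model (L), and $X$ is the support of their dislocation measure. Under their hypotheses $L_\e/|\log\e|\to1$, and the core energy of a sequence with bounded rescaled energy is $O(N_\e)$, hence negligible. Their limit fields are $A=uJ$, up to a constant, and $\mu=\Curl A=-Du$. Thus $\F$ is the functional of \cite[Theorem 4.2]{FPP}.
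\end{remark}

\begin{remark}\label{rem:norm}
If $\F_\e(X_\e,\beta_\e)$ is bounded, the area of the core region tends to zero. In proving (ii) and (iii) we may then assume that $R=I$ and $K_\e\to I$. In model (L) we add $I-K_\e$ to $\beta_\e$ outside the core region. In model (N) we replace $\beta_\e$ there by $R^T\beta_\e$, and we replace $W$ and $\Sb$ by $W(R\,\cdot)$ and $R^T\Sb$.
\end{remark}

From now on we usually omit the subscript $\e$, and $\e$ is taken small enough.

\subsection{Coarse-graining}\label{sec:coarse}

In this subsection we assume that $\F_\e(X,\beta)\le C$. Fix $\delta\in(0,1/4)$ and a small $d_0>0$, and set
\[
U_j:=\{x\in\Om:\dist(x,\de\Om)>jd_0\}\,,\qquad\sigma:=\e\,e^{2\delta L}\,.
\]
Constants may depend on $\delta$, $d_0$ and the energy bound, but not on $\e$.

The energy bound allows a number of cores of order $NL$. We first reduce this number to order $N$ by removing neutral clusters, as is done in the critical regime in \cite{Gin}.

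\begin{lemma}\label{lem:dipoles}
There are $\beta'\in L^2(\Om;\M)$ and a union $H$ of at most $CN$ disjoint closed discs, with total radius at most $CN\sigma$, such that:
\begin{itemize}
\item[(a)] $|\{\beta'\ne\beta\}|\to0$ and $\int_\Om W(\beta')\,dx\le\int_\Om W(\beta)\,dx+C\e^2N$;
\item[(b)] $\Curl\beta'=0$ in $U_2\setminus H$, and the circulation of $\beta'$ around each disc of $H$ belongs to $\e\Sb$.
\end{itemize}
\end{lemma}

\begin{proof}
A maximal $\e$-separated subset of $X\cap U_1$ has at most $CNL$ points, by the bound on the core energy. Run the ball construction from the closed discs of radius $2\e$ centred at these points. Up to time $\delta L+1$ the total radius is at most $C\theta Le^{\delta L}\le CN\sigma$, which tends to zero. We consider only discs that meet $\overline U_2$. For positive times their boundaries lie in $\Om_\e(X)$, and so do the annuli $A_1(B)$ of the $1$-free ones. By \eqref{nonfree} and \eqref{free} there is a time $s_0\in(0,\delta L)$ at which
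\[
\#\{B\text{ not $1$-free}\}+\e^{-2}\sum_{B\ 1\text{-free}}\D(\beta;A_1(B))\le CN\,.
\]
Since $\Sb$ is discrete, \eqref{charge} shows that at most $CN$ of the free discs have $b(B)\ne0$. Let $H$ be the union of these and of the discs that are not free.

Each remaining disc $B$ is free and has $b(B)=0$. So $\beta=K+\nabla w$ in $A_1(B)$, where $K\in\K$ and $\|\nabla w\|_{L^2}^2\le C\D(\beta;A_1(B))$ by \eqref{rig}. Extend $w$ to $B$ as an $H^1$ function with the same bound, and set $\beta':=K+\nabla w$ in $B$. Elsewhere set $\beta':=\beta$. Then (b) holds, and (a) follows from \eqref{growth}.
\end{proof}

From now on $b(D)$ denotes the circulation of $\beta'$. If $D\subset U_2$ is a closed disc with $\de D\cap H=\emptyset$, then $b(D)$ is the sum of the circulations around the discs of $H$ inside $D$. Hence $b$ is additive and takes values in $\e\Sb$.

We apply Proposition \ref{prop:split} to $\beta'$ in $U_2$. As discs we take those of $H$, together with a fixed finite number of discs of radius $\e$ whose centres form a $d_0/3$-net of $U_3$. Let $H^*$ be the union of the doubles of all these discs. Then $V\supset U_3\setminus H^*$, and we obtain $G$ with
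\begin{equation}\label{Gbounds}
\int_{U_3\setminus H^*}|\beta'-G|^2\,dx\le C\e^2NL\,,\qquad\int_{U_3\setminus H^*}|\nabla G|\,dx\le C\theta\sqrt L\,.
\end{equation}

A \emph{starting family} is a family of at most $CN$ closed discs that covers $H^*$, has all radii at least $\sigma$, and has total radius at most $CN\sigma$. One is obtained by enlarging the discs of $H^*$. Let $\B(s)$ be the ball construction issued from a starting family. Since $N\sigma=e^{-(1-2\delta)L}$, its total radius at time $(1-3\delta)L$ tends to zero. For a disc $B$ define
\[
m(B):=\min_{K\in\K}\int_{\de B}|\beta'-K|\,d\Hu\,.
\]
For almost every $s$, the discs $B\in\B(s)$ contained in $U_3$ satisfy $|b(B)|\le m(B)$.

\begin{lemma}\label{lem:circles}
Let $\A(s)\subset\B(s)$ be measurably chosen subfamilies of discs contained in $U_3$. Then
\[
\int_0^\infty\sum_{B\in\A(s)}m(B)\,ds\le C\theta\sqrt L+C\e\sqrt{NL}\,\Big(\int_0^\infty\#\A(s)\,ds\Big)^{1/2}.
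\]
\end{lemma}

\begin{proof}
For $s>0$ the circles lie in $U_3\setminus H^*$. Let $\overline G$ be the mean of $G$ on $\de B$, and let $K$ be a point of $\K$ nearest to $\overline G$. Then $|\beta'-K|\le2|\beta'-\overline G|+\dist(\beta',\K)$, and $|G-\overline G|\le\int_{\de B}|\nabla G|\,d\Hu$ on $\de B$. With $g:=|\beta'-G|+\dist(\beta',\K)$ we get
\[
m(B)\le C\,r(B)\int_{\de B}|\nabla G|\,d\Hu+C\Big(r(B)\int_{\de B}g^2\,d\Hu\Big)^{1/2}.
\]
Sum over $B$ and integrate in $s$. The claim follows from the Cauchy--Schwarz inequality, \eqref{sweep} and \eqref{Gbounds}.
\end{proof}

\begin{lemma}\label{lem:fill}
There are a time $s_*\in((1-4\delta)L,(1-3\delta)L)$ and a field $\tilde\beta$, with $|\{\tilde\beta\ne\beta\}|\to0$, such that:
\begin{itemize}
\item[(a)] in $U_4$ we have $\Curl\tilde\beta=\sum_B\mu_B$, where $B$ runs over the discs of $\B(s_*)$ meeting $U_4$, the measure $\mu_B$ is supported in $\de B$, $\mu_B(\de B)=b(B)$, and $\sum_B|\mu_B|(\de B)\le C\theta$;
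\item[(b)] $\theta^{-2}\D(\tilde\beta;U_4)\to0$;
\item[(c)] for every open square $q\subset U_4$ there are $K^q_\e\in\K$ such that $(\tilde\beta-K_\e^q)/\theta$ is relatively compact in $L^1(q;\M)$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:circles} to the discs meeting $U_4$ during the stated time interval. Since $\int\#\A(s)\,ds\le CNL$, the right-hand side is at most $C\theta L$. Hence $\sum_Bm(B)\le C\theta$ on a set of times of positive measure. Locally $\beta'$ is the gradient of an $H^1$ function. So for almost every time its tangential traces on the circles agree with the pointwise values of $\beta't$. We choose $s_*$ with both properties.

Let $K_B$ attain the minimum in $m(B)$. Set $\tilde\beta:=K_B$ in each disc $B\in\B(s_*)$ meeting $U_4$, and $\tilde\beta:=\beta'$ elsewhere. Then (a) holds with $\mu_B=(\beta'-K_B)t\,\Hu\res\de B$. Also $\theta^{-2}\D(\tilde\beta;U_4)\le CL/N$, which gives (b).

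By \eqref{rigcurl} there are $K_\e^q$ such that $w_\e:=(\tilde\beta-K_\e^q)/\theta$ is bounded in $L^2(q)$. Divide $q$ into $k^2$ equal squares and apply \eqref{rigcurl} on each. This gives a function $w_{\e,k}$, constant on each small square, with
\[
\|w_\e-w_{\e,k}\|_{L^1(q)}\le\frac C\theta\Big(\D(\tilde\beta;q)^{1/2}+\frac1k|\Curl\tilde\beta|(q)\Big)\le C\sqrt{\frac LN}+\frac Ck\,.
\]
For fixed $k$ the functions $w_{\e,k}$ are bounded in a finite dimensional space. This proves (c).
\end{proof}

\subsection{Compactness}

Every open square $q\subset\subset\Om$ lies in $U_4$ for small $d_0$. By Lemma \ref{lem:fill}, $(\beta-K^q_\e)/\theta$ is relatively compact for convergence in measure in $q$. If two squares $q,q'$ overlap, it follows that $(K_\e^q-K_\e^{q'})/\theta$ is bounded. Since $\Om$ is connected, a single sequence $K_\e$ therefore works for all squares. By a diagonal argument, a subsequence of $(\beta-K_\e)/\theta$ converges in measure in $\Om$ to some $w$. In model (N) we may also assume that $K_\e\to R$.

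On each square, $w$ is also the $L^1$ limit of $(\tilde\beta-K_\e)/\theta$. By Lemma \ref{lem:fill}(b), $w$ takes values in the tangent line to $\K$ at $R$, so $w=uRJ$. By Lemma \ref{lem:fill}(a), $u\in BV_{\rm loc}(\Om)$. The fields $e(\beta)/(\e\sqrt{NL})$ are bounded in $L^2$ by \eqref{growth}, so a further subsequence converges weakly to some $S$.

The proof of the $\Gamma$-liminf inequality below uses only that $u\in BV_{\rm loc}(\Om)$, and it gives $|Du|(\Om)<\infty$. As $\Om$ is connected and Lipschitz, Poincar\'e's inequality then yields $u\in BV(\Om)$.

\subsection{$\Gamma$-liminf inequality}

We start with the sharp estimate in a thick annulus.

\begin{lemma}\label{lem:annulus}
For every $\delta\in(0,1)$ there are $T\ge1$ and $\eta>0$ with the following property. Let $A=\{r<|x|<e^Tr\}$ with $r\ge\e/\eta$. Let $\beta\in L^2(A;\M)$ be curl-free, with circulation $b\in\e\Sb$, and suppose that $|\beta-I|\le\eta$ on a set of measure at least $|A|/3$. Then
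\[
\int_AW(\beta)\,dx\ge(1-\delta)\,T\,\e\,\f(b)\,.
\]
\end{lemma}

\begin{proof}
Fix $T$ so large that the right-hand side of \eqref{cell} is at least $(1-\delta/2)T\psi(\xi)$. By scaling we may take $r=1$. If the claim fails, there are $0<\e_j\le\eta_j\to0$ and fields $\beta_j$ satisfying the hypotheses, with circulations $\e_j\xi_j$, such that
\[
\e_j^{-2}\int_AW(\beta_j)\,dx<(1-\delta)T\f(\xi_j)\,.
\]
In particular $\xi_j\ne0$. Write $\beta_j=K_j+\e_j\gamma_j$, with $K_j$ given by \eqref{rig}. By \eqref{charge},
\[
|\xi_j|^2\le C\|\gamma_j\|_{L^2}^2\le C|\xi_j|\,.
\]
Along a subsequence, therefore, $\xi_j=\xi\in\Sb\setminus\{0\}$ and $\gamma_j\weak\gamma$ in $L^2$, where $\gamma$ is curl-free with circulation $\xi$. Since $|\beta_j-I|\le\eta_j$ on a third of $A$, we have $K_j\to I$.

Let $\chi_j$ be the characteristic function of $\{|\gamma_j|\le\e_j^{-1/2}\}$. Then $\chi_j\gamma_j\weak\gamma$. By \eqref{taylor}, lower semicontinuity and \eqref{cell},
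\[
(1-\delta)T\f(\xi)\ge\liminf_j\int_AQ(\chi_j\gamma_j)\,dx\ge\int_AQ(\gamma)\,dx\ge(1-\delta/2)T\f(\xi)\,,
\]
which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}(ii)]
We may assume that the liminf is a finite limit. By Remark \ref{rem:norm} we may also assume that $R=I$ and $K_\e\to I$, so that $\beta\to I$ in measure. Fix $\delta$ and $d_0$, take $\beta'$, $H^*$ and $G$ from Section \ref{sec:coarse}, and take $T$ and $\eta$ from Lemma \ref{lem:annulus}.

\step{1}{Choice of the starting family.}
We must enclose the small regions where the lattice is far from the reference orientation. By the coarea formula and \eqref{Gbounds}, there is $\eta'\in(\eta/4,\eta/2)$ such that
\[
\Hu\big(\{|G-I|=\eta'\}\cap U_3\setminus H^*\big)\le C\theta\sqrt L\le CN\sigma\,.
\]
Define
\[
P_1:=U_3\cap\big(H^*\cup\{|G-I|>\eta'\}\big)\,,\qquad P_2:=\{x\in U_3\setminus H^*:|\beta'-G|>\eta/2\}\,,
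\]
and $P:=P_1\cup P_2$. Then $|\beta'-I|\le\eta$ in $U_3\setminus P$. By the choice of $\eta'$ and by \eqref{Gbounds},
\[
\Per(P_1;U_3)\le CN\sigma\,,\qquad|P_2|\le C\e^2NL\le CN\sigma^2\,.
\]
Moreover $|P|\to0$, since $\beta'\to I$ in measure and $|H^*|\to0$.

Call a disc $D$ \emph{heavy} if its centre is in $U_4$, its radius is in $[\sigma,d_0]$, and $|D\cap P|>|D|/2$. As $|P|\to0$, every heavy disc lies in a concentric open disc $D'\subset U_3$ with $|D'\cap P|=|D'|/2$. If $|D'\cap P_2|\ge|D'|/4$, then $r(D')\le C|D'\cap P_2|/\sigma$. Otherwise $|D'|/4\le|D'\cap P_1|\le|D'|/2$, and the relative isoperimetric inequality gives $r(D')\le C\Per(P_1;D')$.

By Vitali's lemma, there are disjoint discs of this kind whose fivefold dilates cover all heavy discs. Their total radius is at most $CN\sigma$, so their number is at most $CN$. We include the closures of these dilates in the starting family. Let $\B(s)$ be the resulting ball construction, and let $s_*$ and $\tilde\beta$ be given by Lemma \ref{lem:fill}.

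\step{2}{Energy in the discs.}
Let $\B_*$ be the family of discs of $\B(s_*)$ that meet $U_5$. Set
\[
\Lambda:=\sum_{B\in\B_*}\f(b(B))\,,\qquad s_1:=(1-4\delta)L\,,\qquad\Sigma:=\Om\cap\bigcup\B(s_1+T)\,.
\]
Note that $|\Sigma|\to0$. For $0<s\le s_1$, let $\A(s)$ consist of the discs of $\B(s)$ contained in a disc of $\B_*$. Since $b$ is additive and $\f$ is subadditive,
\begin{equation}\label{subadd}
s_1\Lambda\le\int_0^{s_1}\sum_{B\in\A(s)}\f(b(B))\,ds\,.
\end{equation}

Let $B\in\A(s)$ be $T$-free. The disc $e^TB$ has centre in $U_4$ and radius in $[\sigma,d_0]$. It is not covered by the starting family, so it is not heavy. Since $\frac12-e^{-2}>\frac13$, we have $|\beta'-I|\le\eta$ on at least a third of $A_T(B)$. Also $r(B)\ge\sigma\ge\e/\eta$. By Lemma \ref{lem:annulus} and \eqref{free}, the free discs contribute at most
\[
\frac1{(1-\delta)\e}\int_\Sigma W(\beta')\,dx
\]
to the right-hand side of \eqref{subadd}.

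For the other discs we use $\f(b(B))\le Cm(B)$. By Lemma \ref{lem:circles} and \eqref{nonfree}, they contribute at most
\[
C\theta\sqrt L+C\e\sqrt{NL}\sqrt{NT}\le C\theta\sqrt L\,.
\]
Dividing \eqref{subadd} by $\theta L$, we conclude that
\begin{equation}\label{self}
(1-\delta)(1-4\delta)\frac\Lambda\theta\le\frac1{\e^2NL}\int_\Sigma W(\beta')\,dx+\frac C{\sqrt L}\,.
\end{equation}

\step{3}{Passage to the limit.}
By Lemma \ref{lem:fill}(c) and the convergence in measure, $(\tilde\beta-K_\e)/\theta\to uJ$ in $L^1_{\rm loc}(U_4)$. By Lemma \ref{lem:fill}(a), $\theta^{-1}\Curl\tilde\beta$ then converges weakly-$*$ to $-Du$ in $U_5$. The radii of the discs tend to zero, so the measures $\theta^{-1}\sum_{B\in\B_*}b(B)\delta_{x_B}$, where $x_B$ is the centre of $B$, have the same limit in $U_5$. Since $\f$ is even, Reshetnyak's theorem \cite[Theorem 2.38]{AFP} gives
\begin{equation}\label{plastic}
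\int_{U_5}\f(Du)\le\liminf_{\e\to0}\frac\Lambda\theta\,.
\end{equation}

Next choose $\eta_\e\to0$ with $|\{|\beta-I|>\eta_\e\}|\to0$. Let $\chi_\e$ be the characteristic function of $\{\beta'=\beta,\ |\beta-I|\le\eta_\e\}\setminus\Sigma$. Then $\chi_\e\to1$ in measure, so $\chi_\e e(\beta)/(\e\sqrt{NL})\weak S$. By \eqref{taylor2} and lower semicontinuity,
\begin{equation}\label{elastic}
\int_\Om Q(S)\,dx\le\liminf_{\e\to0}\frac1{\e^2NL}\int_{\Om\setminus\Sigma}W(\beta')\,dx\,.
\end{equation}
Combining \eqref{self}, \eqref{plastic}, \eqref{elastic} and Lemma \ref{lem:dipoles}(a), we obtain
\[
\int_\Om Q(S)\,dx+(1-\delta)(1-4\delta)\int_{U_5}\f(Du)\le\liminf_{\e\to0}\F_\e(X_\e,\beta_\e)\,.
\]
It remains to let $\delta\to0$ and $d_0\to0$.
\end{proof}

\subsection{$\Gamma$-limsup inequality}\label{sec:limsup}

The recovery sequence of \cite{FPP} spreads the dislocations over $\Om$. We place them on walls of Read--Shockley type instead, so that each is screened at distance $1/N$. Related walls are constructed in \cite{LL,FGS,ST}.

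\begin{proof}[Proof of Theorem \ref{thm:gamma}(iii)]
We may assume that $R=I$.

\step{1}{Walls.}
Let $\Gamma_j$ be finitely many fixed closed segments that meet only at endpoints. Let $v_j\in\R^2$ be bounded vectors, possibly depending on $\e$. We construct a set $X$ of at most $CN$ points, vectors $\xi_x\in\Sb$ and a field $Z$ such that
\begin{gather}
\Curl Z=\sum_{x\in X}\xi_x\delta_x-N\sum_jv_j\,\Hu\res\Gamma_j\,,\qquad|Z|\le CN+\frac C{\dist(\cdot,X)}\,,\label{Z1}\\
\int_{\Om_\e(X)}|Z|^2\,dx\le CNL\,,\label{Z2}\\
\int_{\Om_\e(X)}Q(Z)\,dx\le NL\sum_j\f(v_j)\Hu(\Gamma_j)+CN\sqrt L\,.\label{Z3}
\end{gather}
Moreover $Z$ will vanish at distance greater than $1/N$ from the lines containing the $\Gamma_j$.

Consider one segment $\Gamma$, with vector $v$. Choose positively oriented orthonormal coordinates in which $\Gamma=[0,\ell]\times\{0\}$. Write $v=\sum_k\lambda_k\xi_k$ optimally in \eqref{phi}, with the $\xi_k$ in a fixed finite set and the $\lambda_k$ bounded. For $1\le i\le N\ell$, put $\lfloor i\lambda_k\rfloor-\lfloor(i-1)\lambda_k\rfloor$ points with Burgers vector $\xi_k$ in the interval $[(i-1)/N,i/N]$, for each $k$. Space all the points of an interval evenly in its middle half. Doing this for every segment defines $X$ and the $\xi_x$. The points of $X$ are at mutual distance at least $c/N$, for some $c\in(0,1/4)$, and
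\[
\sum_{x\in X}\psi(\xi_x)\le N\sum_j\f(v_j)\Hu(\Gamma_j)\,.
\]

Let $\chi$ be a smooth cut-off with values in $[0,1]$, equal to $1$ near $0$ and vanishing on $[c/2,\infty)$. Set
\[
Z_0(y):=\sum_{x\in X}\chi(N|y-x|)\,\beta_0(\xi_x)(y-x)\,.
\]
Then $\Curl Z_0=\sum_x(\xi_x\delta_x-f_x)$, where $f_x$ is supported in $\overline B_{c/(2N)}(x)$, $|f_x|\le CN^2$ and $\int f_x=\xi_x$. The summands of $Z_0$ have disjoint supports, and $\log(1/(N\e))=L$. Hence
\[
\int_{\Om_\e(X)}Q(Z_0)\,dx\le L\sum_x\psi(\xi_x)\,,\qquad\int_{\Om_\e(X)}|Z_0|^2\,dx\le CNL\,.
\]

We return to the segment $\Gamma$ and set $f:=\sum_{x\in X\cap\Gamma}f_x$, $\varrho:=\frac N2\chi_{(-1/N,1/N)}$ and
\[
p(x_1):=\int_\R f(x_1,y)\,dy-Nv\,\chi_{(0,\ell)}(x_1)\,,\qquad\Pi(x_1):=\int_{-\infty}^{x_1}p(y)\,dy\,.
\]
We have $|p|\le CN$, and $\Pi(i/N)=\sum_k(\lfloor i\lambda_k\rfloor-i\lambda_k)\xi_k$ for $0\le i\le N\ell$. Therefore $|\Pi|\le C$. Define $Z_\Gamma$ by
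\begin{align*}
Z_\Gamma e_1&:=Nv\,\chi_{(0,\ell)}(x_1)\chi_{(0,\infty)}(x_2)-\int_{-\infty}^{x_2}\big(f(x_1,y)-p(x_1)\varrho(y)\big)\,dy\,,\\
Z_\Gamma e_2&:=\Pi(x_1)\varrho(x_2)\,.
\end{align*}
Then $\Curl Z_\Gamma=f-Nv\,\Hu\res\Gamma$. Moreover $|Z_\Gamma|\le CN$ and $Z_\Gamma=0$ for $|x_2|>1/N$, so $\int_\Om|Z_\Gamma|^2\,dx\le CN$. The field $Z:=Z_0+\sum_jZ_{\Gamma_j}$ satisfies \eqref{Z1}--\eqref{Z3}.

\step{2}{Piecewise constant limits.}
Let $\Om^+\supset\Om$ be an open polygon. Suppose that $u$ and $S$ are constant on each cell of a finite polygonal partition of $\Om^+$, with interior edges $\Gamma_j$. Set
\[
F_\e:=K(\theta u)+\e\sqrt{NL}\,S\,.
\]
Then $\Curl F_\e=\theta\sum_jv_j\Hu\res\Gamma_j$ in $\Om^+$. Since $\e\sqrt{NL}\ll\theta$, the vector $v_j$ converges to the density of $-Du$ on $\Gamma_j$. Take $X$ and $Z$ from Step 1. Define $\beta:=F_\e+\e Z$ in $\Om_\e(X)$ and $\beta:=I$ in the core region. By \eqref{Z1} we have $\Curl(F_\e+\e Z)=\e\sum_x\xi_x\delta_x$ in $\Om$, so $(X,\beta)$ is admissible. Its core energy is $O(N)$.

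In $\Om_\e(X)$ write $\beta=K(\theta u)+\e Y$, with $Y:=\sqrt{NL}\,S+Z$. Where $\dist(\cdot,X)>L\e$ we have $\e|Y|\le C(\theta+1/L)\to0$. On the rest of $\Om_\e(X)$ the integral of $|Y|^2$ is at most $CN\log L$, because $L\theta\to0$. So \eqref{taylor} and \eqref{Z2} give
\[
\e^{-2}\int_\Om W(\beta)\,dx\le\int_{\Om_\e(X)}Q(Y)\,dx+o(NL)\,.
\]
The fields $Z\chi_{\Om_\e(X)}/\sqrt{NL}$ are bounded in $L^2$ and supported in sets of vanishing measure. They converge weakly to zero, so the mixed term in the expansion of $Q(Y)$ is negligible. By \eqref{Z3},
\begin{equation}\label{upper}
\limsup_{\e\to0}\F_\e(X,\beta)\le\int_\Om Q(S)\,dx+\int_{\Om^+}\f(Du)\,.
\end{equation}
Finally, $\beta=F_\e$ outside a set of vanishing measure. Hence $(\beta-I)/\theta\to uJ$ and $e(\beta)/(\e\sqrt{NL})\to S$ in measure. The second sequence is bounded in $L^2$, so it also converges weakly.

\step{3}{Density.}
Extend $u\in BV(\Om)$ to $\R^2$ so that $|Du|(\de\Om)=0$, and let $\eta>0$. Mollification, followed by interpolation on a fine triangulation, gives a polygon $\Om^+\supset\Om$ and a continuous piecewise affine function $w$ with
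\[
\|w-u\|_{L^1(\Om)}<\eta\,,\qquad\int_{\Om^+}\f(\nabla w)\,dx<\int_\Om\f(Du)+\eta\,.
\]
For $a\in(0,1)$, the function $w_a:=\eta\lfloor w/\eta+a\rfloor$ is piecewise constant on polygons, and $|w_a-w|\le\eta$. By the coarea formula, the average of $\int_{\Om^+}\f(Dw_a)$ over $a$ equals $\int_{\Om^+}\f(\nabla w)\,dx$. We choose $a$ for which the value does not exceed the average.

We also approximate $S$ in $L^2$ by fields that are constant on squares, and apply Step 2 on a common refinement of the two partitions. With $K_\e=I$, the convergence of Definition \ref{def:conv} is metrisable on sets of bounded energy. A diagonal argument completes the proof.
\end{proof}

\section{The Read--Shockley law}\label{sec:RS}

We now consider model (N) with a fixed angle $\theta$, letting first $\e\to0$ and then $\theta\to0$. For a unit vector $\nu$, let $\Om$ be the open unit square centred at the origin with two sides orthogonal to $\nu$. Let $u_\nu$ be the characteristic function of $\{x\cdot\nu>0\}$. The energy of a flat grain boundary is
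\[
\gamma(R,\theta,\nu):=\inf\Big\{\liminf_{\e\to0}\e E_\e(X_\e,\beta_\e):\ \beta_\e\to Re^{\theta u_\nu J}\text{ in measure}\Big\}\,,
\]
where the pairs $(X_\e,\beta_\e)$ are admissible.

\begin{theorem}\label{thm:RS}
For every $R\in SO(2)$ and every unit vector $\nu$,
\[
\lim_{\theta\to0}\frac{\gamma(R,\theta,\nu)}{|\theta|\,|\log|\theta||}=\f_R(\nu)\,.
\]
\end{theorem}

\begin{proof}
We may assume that $R=I$. We take $\theta>0$; for $\theta<0$ replace $u_\nu$ by $-u_\nu$. With $N=\theta/\e$ we have $\e E_\e=\theta|\log\theta|\,\F_\e$. Let $\theta_j\to0$.

\step{1}{Upper bound.}
For small fixed $\theta$, take the pairs constructed in Step 2 of Section \ref{sec:limsup}, with $\Om^+=\Om$, $S=0$ and $u=u_\nu$. Their strains equal $e^{\theta u_\nu J}$ outside a strip of width $2\e/\theta$. Let $g(\theta)$ be the upper limit of $\e E_\e$ along these pairs as $\e\to0$, so that $\gamma(I,\theta,\nu)\le g(\theta)$.

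Choose $\e_j\to0$ such that $\theta_j/\e_j\ge j|\log\e_j|$ and $\e_jE_{\e_j}\ge\min\{g(\theta_j),1\}-\theta_j$. Then \eqref{regime} holds along this sequence, and \eqref{upper} gives
\begin{equation}\label{gupper}
\limsup_j\frac{g(\theta_j)}{\theta_j|\log\theta_j|}\le\f(\nu)\,.
\end{equation}

\step{2}{Lower bound.}
By the definition of $\gamma$, there are $\e_j\to0$ and admissible pairs $(X_j,\beta_j)$ such that $\theta_j/\e_j\ge j|\log\e_j|$ and
\[
\e_jE_{\e_j}(X_j,\beta_j)\le\gamma(I,\theta_j,\nu)+\theta_j\,,\qquad\big|\{|\beta_j-e^{\theta_ju_\nu J}|>\theta_j^2\}\big|\le1/j\,.
\]
By Step 1, $\F_{\e_j}(X_j,\beta_j)$ is bounded. Also $(\beta_j-I)/\theta_j\to u_\nu J$ in measure. So every subsequence has a further subsequence converging to $(I,S,u_\nu)$ for some $S$. Theorem \ref{thm:gamma}(ii) gives $\liminf_j\F_{\e_j}(X_j,\beta_j)\ge\f(\nu)$, which is the required bound.
\end{proof}

Let now $W=\dist^2(\cdot,SO(2))$ and $\Sb=\tau\Z^2$. Then $Q_R(F)=|F^{\rm sym}|^2$, which is isotropic elasticity with shear modulus $1$ and Poisson ratio $0$. The classical formula for an edge dislocation gives $\psi_R(\xi)=|\xi|^2/(4\pi)$. On $\tau\Z^2$ we have $|\xi|^2\ge\tau(|\xi_1|+|\xi_2|)$, with equality at $\pm\tau e_1$ and $\pm\tau e_2$. Therefore
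\begin{equation}\label{explicit}
\f_R(\xi)=\frac\tau{4\pi}\big(|R\xi\cdot e_1|+|R\xi\cdot e_2|\big)\,.
\end{equation}

\begin{corollary}\label{cor:RS}
Let $W=\dist^2(\cdot,SO(2))$ and $\Sb=\tau\Z^2$.
\begin{itemize}
\item[(a)] The interfacial density $\Phi$ of \cite[Theorem 2.6]{FGS} satisfies \eqref{intro RS}.
\item[(b)] Let $\Om=(-\frac12,\frac12)^2$ and $0<a<\frac12$. Let $M(\e,\theta)$ be the infimum of $\e E_\e$ over admissible pairs with $\beta=e^{\pm\theta J/2}$ in $\Om_\e(X)\cap\{\pm x_1>a\}$. Then
\[
\frac{M(\e,\theta)}{\theta|\log\theta|}\to\frac\tau{4\pi}\qquad\text{as }\e\to0,\ \theta\to0^+\text{ and }\frac{\e|\log\e|}\theta\to0\,.
\]
\end{itemize}
\end{corollary}

\begin{proof}
(a) The model of \cite{FGS} has core radius $\lambda\e$ and circulations in $\tau\e\Z^2$. Put $\e':=\lambda\e$ and take $\kappa=1$ and the lattice $(\tau/\lambda)\Z^2$. Then their rescaled energy is $\lambda\e'E_{\e'}$. By their $\Gamma$-convergence theorem, $\Phi(Re^{\theta J},R,\nu)$ is the value of the $\Gamma$-limit at $Re^{\theta u_\nu J}$ on the unit square.

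Each of their configurations of finite energy is admissible here, once the strain is reset in the core region. Hence $\Phi\ge\lambda\gamma$. Conversely, the fields $F_{\e'}+\e'Z$ used to define $g$ have curl equal to a finite sum of Dirac masses with lattice weights, and they converge in $L^1$. They are thus competitors in \cite{FGS}, and $\Phi\le\lambda g$. Now use Theorem \ref{thm:RS}, \eqref{gupper} and \eqref{explicit}. The factor $\lambda$ cancels.

(b) With $N=\theta/\e$, condition \eqref{regime} holds. The construction of Section \ref{sec:limsup} for $S=0$ and $u=u_{e_1}-\frac12$ satisfies the boundary conditions, and \eqref{upper} gives the upper bound.

By Theorem \ref{thm:gamma}(i), almost minimisers converge along a subsequence to some $(R,S,u)$. The boundary conditions force $R=I$. They also force $u$ to be constant on each lateral strip, with values differing by $1$. By \eqref{explicit},
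\[
\int_\Om\f(Du)\ge\frac\tau{4\pi}|D_1u|(\Om)\ge\frac\tau{4\pi}\,,
\]
and Theorem \ref{thm:gamma}(ii) gives the lower bound.
\end{proof}

\section{Conclusions and perspectives}

The energy of linearised polycrystals is the $\Gamma$-limit throughout the range $|\log\e|\ll N_\e\ll1/\e$. Neither the separation of dislocations nor the linearity of the elastic energy is needed, and the limit depends on $W$ only through its Hessian on the well. At the upper end of the range, its plastic density is the leading coefficient of the grain boundary energy at small angles.

We have determined only the leading term of \eqref{RS}. Our lower bound has an error $o(\theta|\log\theta|)$. We do not prove that the error is $O(\theta)$, as it is in the linear setting of \cite{GT}, nor that the constant $A$ exists. That constant should depend on the core energy and on the fine arrangement of the dislocations in the wall.

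The argument is also strictly two-dimensional. Extending it to networks of dislocation lines would require substitutes for both the ball construction and Proposition \ref{prop:split}.

\end{document}
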